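\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sq}{\mathsf{S}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\coker}{coker}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[Relative excellence and forms in $I^n$]{Relative excellence of
  Pfister quadrics and forms of dimension $2^n+2^{n-1}$ in $I^n$}
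\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $F$ be a field of characteristic different from $2$, and let $I^nF$
be the $n$-th power of the fundamental ideal of its Witt ring, with
$n\geq2$. By the Arason--Pfister Hauptsatz, a nonzero anisotropic form
in $I^nF$ has dimension at least $2^n$, with equality only if it is
similar to a Pfister form. The next dimension that occurs is
$2^n+2^{n-1}$, by work of Vishik~\cite{Vis} and Karpenko~\cite{Kar}.
Hoffmann~\cite{Hof} conjectured that every anisotropic form of this
dimension in $I^nF$ is the tensor product of an $(n-2)$-fold Pfister
form and an Albert form, i.e., a $6$-dimensional form in $I^2F$. These
products are one of the three families in Kahn's conjectural
answer~\cite{Kahn} to Knebusch's problem~\cite{Kn} of classifying the
forms of height~$2$. The conjecture is trivial for $n=2$. It is a
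theorem of Pfister~\cite{Pf} for $n=3$ and of Hoffmann~\cite{Hof} for
$n=4$. As far as we know, no case with $n\geq5$ has been settled, even
up to extensions of odd degree.

A standard way to obtain structure theorems of this kind is to make the
form isotropic over a suitable field and to descend its anisotropic
kernel. Descent is always possible for quadratic extensions and for
function fields of conics: these extensions are \emph{excellent}. For
conics this is due to Arason~\cite{Ara}, and Merkurjev and
Tignol~\cite{MT} extended it to hermitian and generalized quadratic
forms in all characteristics. The method stops there, since
Izhboldin~\cite{Izh} showed that the function field of an $n$-fold
Pfister form need not be excellent when $n\geq3$.

In this paper we prove Hoffmann's conjecture for all $n$, up to an
extension of odd degree: \emph{every anisotropic form of dimension
$2^n+2^{n-1}$ in $I^nF$ becomes the product of an $(n-2)$-fold Pfister
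form and an Albert form over some finite extension of $F$ of odd
degree} (Theorem~\ref{thm:main}). The form stays anisotropic over that
extension, by Springer's theorem. In particular, the conjecture holds
over every field that has no proper extension of odd degree. We are not
able to remove the extension in general, so the conjecture over an
arbitrary field remains open.

The first ingredient is a relative excellence theorem that holds for
all Pfister quadrics: if $\pi$ is a Pfister form, then up to extensions
of odd degree the function field of $\pi\otimes\langle1,-d\rangle$ is
excellent for the multiples of $\pi$ (Theorem~\ref{thm:excel}). It
allows us to turn a sufficiently large family of quadratic splitting
fields of a form into a Pfister divisor. The second ingredient is a
computation of Chern classes on the Grassmannian of planes, which
produces such a family, of exactly the dimension needed. Two of our
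tools are adapted from earlier work. The parity argument in
Proposition~\ref{prop:BU} is a variant of the algebraic proofs of the
Borsuk--Ulam theorem (see~\cite{AP}). The use of degrees modulo~$2$ on
symmetric squares comes from Rost's degree formula~\cite{Mer}, and the
squaring of cycles is the one behind the Steenrod operations on Chow
groups~\cite{Bro}.

The families in question are introduced in \S\ref{sec:odd}. Relative
excellence is proved in \S\ref{sec:excel} and used in \S\ref{sec:div} to
construct Pfister divisors. The forms of dimension $2^n+2^{n-1}$ are
treated in \S\ref{sec:main}. An appendix proves the facts that we need
about cycles on symmetric squares.

Quadratic forms are nondegenerate, and $b$ denotes the symmetric
bilinear form with $b(v,v)=\varphi(v)$. We write
$\pf{d}=\langle1,-d\rangle$ and count $\langle1\rangle$ as the $0$-fold
Pfister form. A \emph{multiple} of $\pi$ is a form isometric to
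$\pi\otimes\psi$ for some $\psi$. Besides Springer's theorem, we freely
use the following facts from \cite{Lam}. An anisotropic form that
becomes isotropic over $F(\sqrt d)$ has a subform $\lambda\pf{d}$. An
anisotropic form that becomes hyperbolic over the function field
$F(\rho)$ of a Pfister form $\rho$ is a multiple of $\rho$. The function
field of an isotropic form is purely transcendental. A field is
\emph{odd-closed} if it has no proper finite extension of odd degree.
Such a field is infinite, and by Zorn's lemma $F$ has an odd-closed
extension that is a directed union of finite extensions of odd degree.
A \emph{variety} is an integral quasi-projective $F$-scheme, and $\Ch$
stands for Chow groups modulo~$2$. As in \cite{Ful}, Chern classes are
operators on these groups, so varieties are allowed to be singular.

\section{Odd families}
\label{sec:odd}

\subsection{The definition}

Call a scheme of finite type over $F$ \emph{even} if all its closed
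points have even degree. The projective quadric of an anisotropic form
is even, and so is every scheme that maps to an even scheme. A variety
$U$ is \emph{almost complete} if it is the complement of an even closed
subset in a projective variety. The localization sequence then shows
that the degree of zero-cycles induces a map
\[
\deg\colon\Ch_0(U)\to\ZZ/2.
\]
If $U$ is almost complete, so are its open subvarieties with even
complement. So is every variety that is projective over $U$, as one sees
by taking its closure in $\overline U\times\PP^m$ for a compactification
$\overline U$ with even boundary. This includes the closed subvarieties
of $U$.

A \emph{modification} of $U$ is a composite $U'\to U$ of morphisms of
varieties of the following two kinds: open immersions with even
complement, and projective surjective morphisms that are generically
finite of odd degree. For instance, the normalization of $U$ in an
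extension of $F(U)$ of odd degree is a modification.

\begin{definition}
  An \emph{odd family} is a triple $(U,\LL,\omega)$ where $U$ is an
  almost complete variety, $\LL$ is a line bundle on $U$ such that
  \[
  \deg\bigl(c_1(\LL)^{\dim U}\cap[U]\bigr)=1,
  \]
  and $\omega$ is a nowhere vanishing section of $\LL^{\otimes2}$. The
  \emph{dimension} of the family is $\dim U$.
\end{definition}

At any point $P\in U$ we may write $\omega=\epsilon\ell^{\otimes2}$ with
$\ell$ a generator of $\LL$ and $\epsilon\in\OO_P^\times$. The residue
of $\epsilon$ is an element $\omega(P)\in F(P)^\times$, well defined up
to squares. We simply write $\omega\in F(U)^\times$ for the value at the
generic point. By the projection formula, an odd family pulls back to an
odd family on every modification of $U$.

\subsection{Specialization of vectors}

Let $(U,\LL,\omega)$ be an odd family and let $\varphi$ be an
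anisotropic form on an $F$-vector space $V$. We say that
$v\in V\otimes F(U)$ is \emph{regular} if for each $P\in U$ some
$F(U)$-multiple $v_P$ of $v$ lies in $V\otimes\OO_P$ and satisfies
$\varphi(v_P)\in\OO_P^\times$.

\begin{lemma}
  \label{lem:reg}
  The form $\varphi$ is anisotropic over $F(U)$. Given finitely many
  nonzero vectors in $V\otimes F(U)$, there is a normal birational
  modification of $U$ on which they are all regular.
\end{lemma}

\begin{proof}
  Each vector defines a rational map from $U$ to $\PP(V)$. These maps
  become morphisms when $U$ is replaced by the normalization of the
  closure of their joint graph. The inverse images of the quadric
  $\varphi=0$ are even. They are proper subsets, because $U$ carries a
  zero-cycle of odd degree. This proves the first assertion, and
  removing these subsets proves the second.
\end{proof}

\begin{remark}
  \label{rem:spec}
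  Suppose $U$ is normal and let $P\in U$. For a regular vector $v$, the
  residue $\overline v\in V\otimes F(P)$ of $v_P$ is well defined up to
  a scalar, and $\varphi(\overline v)\neq0$. Orthogonal regular vectors
  have orthogonal residues. If $v$, $v'$ are regular and
  $\varphi(v')=a\omega^i\varphi(v)$ with $a\in F^\times$ and
  $i\in\{0,1\}$, then
  \[
  \varphi(\overline{v'})\in
  a\,\omega(P)^i\varphi(\overline v)\,F(P)^{\times2},
  \]
  because a unit of $\OO_P$ that is a square in $F(U)$ is the square of
  a unit.

  In particular, let $\pi$ be a form over $F$ and suppose
  $\varphi_{F(U)}$ has a subform $\pi\otimes\pf{\omega}\otimes\psi$.
  Diagonalize $\pi$ and $\psi$ and make the resulting orthogonal basis
  of this subform regular. Then $\varphi_{F(P)}$ has a subform
  $\pi\otimes\pf{\omega(P)}\otimes\overline\psi$ with
  $\dim\overline\psi=\dim\psi$, for every point $P$.
\end{remark}

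\subsection{A Borsuk--Ulam theorem}

\begin{prop}
  \label{prop:BU}
  Let $(U,\LL,\omega)$ be an odd family with $U$ normal, and let
  $k\leq\dim U$. Let $g_1$, \dots, $g_k$ be regular functions on $U$ of
  the form $g_i=a_i\omega f_i^2$ with $a_i\in F^\times$ and
  $f_i\in F(U)$. There is a closed subvariety $U'\subset U$ of
  codimension $k$ on which every $g_i$ vanishes and to which $\LL$ and
  $\omega$ restrict as an odd family.
\end{prop}

\begin{proof}
  The section $a_i^{-1}g_i\omega$ of $\LL^{\otimes2}$ is the square of a
  rational section $\sigma_i$ of $\LL$. Since $U$ is normal, $\sigma_i$
  is a global section, and it has the same zeros as $g_i$. Suppose
  $Z\subset U$ is a closed subvariety of positive dimension on which the
  family is odd. The class $c_1(\LL)\cap[Z]$ is represented by a cycle
  supported on the zeros of $\sigma_i$ in $Z$, and the family is odd on
  at least one component of this cycle. Starting from $Z=U$, we apply
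  this for $i=1$, \dots, $k$ in turn.
\end{proof}

For $k=\dim U$, the subvariety $U'$ is a closed point of odd degree.

\section{Relative excellence}
\label{sec:excel}

In this section and the next, $\pi=\langle a_0,\dots,a_{r-1}\rangle$ is
a Pfister form over $F$, with $a_0=1$.

\subsection{Multiples of a Pfister form}

The following lemma is well known; see~\cite{WS}.

\begin{lemma}
  \label{lem:mult}
  Let $\varphi$ be an anisotropic multiple of $\pi$.
  \begin{enumerate}
  \item[(i)] If $\varphi$ represents $\lambda\neq0$, then
    $\varphi\simeq\lambda\pi\perp\varphi'$ for some multiple $\varphi'$
    of $\pi$.
  \item[(ii)] If $\varphi\simeq\varphi_1\perp\varphi_2$ and $\varphi_1$
    is a multiple of $\pi$, then so is $\varphi_2$.
  \item[(iii)] If $\varphi$ has a subform
    $\varphi_1\perp\lambda\pi\perp\langle-d\lambda\rangle$ where
    $\varphi_1$ is a multiple of $\pi$, then it has a subform
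    $\varphi_1\perp\lambda\pi\otimes\pf{d}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Write $\varphi=\pi\otimes\langle\mu_1,\dots,\mu_m\rangle$ and
  $\lambda=\sum\mu_i\pi(x_i)$. The nonzero values of $\pi$ are
  similarity factors, so we may replace $\mu_i$ by $\mu_i\pi(x_i)$
  whenever $x_i\neq0$. Then $\langle\mu_1,\dots,\mu_m\rangle$ represents
  $\lambda$, which gives~(i). Part~(ii) follows from (i) and Witt
  cancellation by induction on $\dim\varphi_1$. For~(iii), apply (ii)
  and (i) to the orthogonal complement of $\varphi_1\perp\lambda\pi$.
\end{proof}

\begin{prop}
  \label{prop:sub}
  Let $\rho=\pi\otimes\pf{d}$ be anisotropic, and let $\varphi$ be an
  anisotropic multiple of $\pi$ that becomes isotropic over $F(\rho)$.
  Over some extension of $F$ of odd degree, $\varphi$ has a subform
  similar to $\rho$.
\end{prop}

\begin{proof}
  We may assume that $F$ is odd-closed. Let $V$ be the space of
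  $\varphi$. We have $\dim V>r$: otherwise $\pi$ would become isotropic,
  hence hyperbolic, over $F(\rho)$, and would be a multiple of $\rho$.

  Let $q=\pi\perp\langle-d\rangle$ and let $U\subset\PP^r$ be the
  complement of the quadric $q=0$. Then $(U,\OO(1),q)$ is an odd family.
  Write its generic point as $x=(x_0,\dots,x_r)$ with $x_r=1$, and put
  \[
  E=F(U),\qquad E_0=F(x_1,\dots,x_{r-1}),\qquad
  \delta=q(x)-x_0^2\in E_0.
  \]
  The form $\rho$ is isotropic over $E_0(\sqrt{-\delta})$, hence so is
  $\varphi$. Therefore $\varphi_{E_0}$ has a subform
  $\lambda\langle1,\delta\rangle$, and $\varphi_E$ represents both
  $\lambda$ and $\lambda q(x)$. By Lemma~\ref{lem:mult}(i), the space
  $V\otimes E$ contains pairwise orthogonal vectors $u_0$, \dots,
  $u_{r-1}$ and a further vector $v$ such that
  \[
  \varphi(u_i)=\lambda a_i\qquad\text{and}\qquad\varphi(v)=\lambda q(x).
  \]
  Let $w=\sum_{i<r}x_iu_i$. We replace $U$ by a normal birational
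  modification on which $v$ and the $u_i$ are regular.

  For $P\in U$, choose $f$, $f'\in E^\times$ such that $\lambda/f^2$ is
  a unit at $P$ and $x/f'$ is a unimodular vector over $\OO_P$. Then
  $q(x/f')$ is a unit. By regularity and normality, the vectors $u_i/f$
  and $v/(ff')$ lie in $V\otimes\OO_P$, and hence so does $w/(ff')$.
  Denote the residues of these normalized quantities by
  $\overline\lambda$, $\overline x$, $\overline u_i$, $\overline v$,
  $\overline w$. They satisfy
  \begin{equation}
    \label{eq:res}
    \varphi(\overline u_i)=\overline\lambda a_i,\qquad
    \varphi(\overline v)=\overline\lambda q(\overline x)\neq0,\qquad
    \varphi(\overline v)-\varphi(\overline w)
    =-d\overline\lambda\,\overline x_r^2.
  \end{equation}

  Let $D\subset U$ be the closed subset where $\overline x_r=0$, so that
  $\dim D\leq r-1$. By~\eqref{eq:res}, the lines spanned by
  $\overline v$ and $\overline w$ define two morphisms from $D$ to the
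  complement of the quadric $\varphi=0$ in $\PP(V)$. This complement is
  a homogeneous space under $\SO(\varphi)$, of dimension at least $r$.
  Hence the pairs $(P,\gamma)\in D\times\SO(\varphi)$ for which
  $\gamma\overline v$ is proportional to $\overline w$ form a closed
  subset of dimension less than $\dim\SO(\varphi)$. The variety
  $\SO(\varphi)$ is rational and $F$ is infinite, so we may choose
  $\gamma\in\SO(\varphi)(F)$ outside the projection of this subset.
  After substituting $\gamma v$ for $v$, we have
  \begin{equation}
    \label{eq:generic}
    \overline v\neq\overline w\qquad\text{at every point of $D$.}
  \end{equation}

  The $r$ functions
  \[
  g_i=\frac{b(v-w,u_i)^2}{\lambda^2q(x)}\qquad(0\leq i<r)
  \]
  are regular on $U$, and each is $q(x)$ times a square. By
  Proposition~\ref{prop:BU} they have a common zero $P\in U(F)$. At this
  point $\overline v-\overline w$ is orthogonal to every
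  $\overline u_i$, hence also to $\overline w$. Thus \eqref{eq:res}
  gives
  \[
  \varphi(\overline v-\overline w)=-d\overline\lambda\,\overline x_r^2.
  \]
  If $\overline x_r=0$, then $\overline v=\overline w$ because $\varphi$
  is anisotropic, contrary to~\eqref{eq:generic}. So
  $\overline x_r\neq0$, and $\varphi$ has the subform
  $\overline\lambda\pi\perp\langle-d\overline\lambda\rangle$. We
  conclude by Lemma~\ref{lem:mult}(iii).
\end{proof}

\begin{thm}
  \label{thm:excel}
  Let $\rho=\pi\otimes\pf{d}$ be anisotropic, and let $\varphi$ be an
  anisotropic multiple of $\pi$. Among all the decompositions
  \[
  \varphi_L\simeq(\rho_L\otimes\psi)\perp\varphi'
  \]
  over all the extensions $L/F$ of odd degree, choose one with
  $\dim\varphi'$ minimal. Then $\varphi'$ is anisotropic over $L(\rho)$.
  In particular, the anisotropic kernel of $\varphi_{L(\rho)}$ is
  defined over $L$.
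\end{thm}

\begin{proof}
  The form $\varphi'$ is an anisotropic multiple of $\pi_L$ by
  Lemma~\ref{lem:mult}(ii). If it were isotropic over $L(\rho)$,
  Proposition~\ref{prop:sub} would contradict the minimality.
\end{proof}

\subsection{Arbitrary forms}

The next result is not needed in the sequel. It bounds the failure of
excellence for forms that have no Pfister divisor.

\begin{cor}
  Let $F$ be odd-closed, let $\rho$ be an anisotropic $n$-fold Pfister
  form with $n\geq2$, and let $\varphi$ be any form over $F$. Put
  $e=\dim(\varphi_{F(\rho)})_{\an}$. There is a form over $F$ of
  dimension at most $(2^{n-1}-1)e$ that is Witt equivalent to $\varphi$
  over $F(\rho)$.
\end{cor}

\begin{proof}
  Let $\rho_j$ be the product of the first $j$ binary factors of $\rho$.
  Since $\rho$ is isotropic over $F(\rho_j)$, we have
  $\dim(\varphi_{F(\rho_j)})_{\an}\leq e$. We construct forms
  $\varphi_j$ of dimension at most $(2^{j-1}-1)e$ that are Witt
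  equivalent to $\varphi$ over $F(\rho_j)$. The field $F(\rho_2)$ is
  purely transcendental over the function field of a conic, so
  $\varphi_2$ exists by \cite{Ara,MT}. Given $\varphi_j$, the form
  $(\varphi\perp-\varphi_j)_{\an}$ is a multiple of $\rho_j$. By
  Theorem~\ref{thm:excel}, its anisotropic kernel over $F(\rho_{j+1})$
  comes from a form $\varphi'$ over $F$, and
  $\dim\varphi'\leq e+\dim\varphi_j$. Take
  $\varphi_{j+1}=\varphi_j\perp\varphi'$.
\end{proof}

\section{Pfister divisors}
\label{sec:div}

Let $\varphi$ be a nonzero anisotropic form of even dimension over $F$.
Its \emph{height} is the number of nonzero values taken by
$\dim(\varphi_K)_{\an}$ as $K$ runs over the field extensions of $F$.

\begin{definition}
  A \emph{splitting family} for $\varphi$ is an odd family
  $(U,\LL,\omega)$ such that $\varphi$ is hyperbolic over
  $F(U)(\sqrt\omega)$.
\end{definition}

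Since $\varphi_{F(U)}$ is anisotropic, the condition means that it is a
multiple of $\pf{\omega}$.

Suppose that $\varphi$ is a multiple of $\pi$. We define the
\emph{defect} of a splitting family, with respect to $\pi$, to be the
least dimension of a form $\varphi'$ such that
\begin{equation}
  \label{eq:defect}
  \varphi_E\simeq(\pi\otimes\pf{\omega}\otimes\psi)\perp\varphi'
\end{equation}
over some extension $E/F(U)$ of odd degree. Here $\psi=0$ is allowed.

\begin{lemma}
  \label{lem:step}
  If $\varphi$ has a splitting family of dimension $m\geq r-1$ with
  nonzero defect, then it has one of dimension $m-(r-1)$ with strictly
  smaller defect.
\end{lemma}

\begin{proof}
  After a modification, we may assume that the defect is realized by a
  decomposition~\eqref{eq:defect} over $E=F(U)$. By
  Lemma~\ref{lem:mult}(ii), the form $\varphi'$ is a multiple of $\pi$
  and also a multiple of $\pf{\omega}$. Pick a nonzero vector $u_0$ in
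  the space of $\varphi'$ and let $\lambda=\varphi(u_0)$. By
  Lemma~\ref{lem:mult}(i) and Witt's extension theorem, this space
  contains vectors $u_1$, \dots, $u_{r-1}$ and $v$ such that $u_0$,
  \dots, $u_{r-1}$ are pairwise orthogonal and
  \[
  \varphi(u_i)=\lambda a_i,\qquad\varphi(v)=-\omega\lambda,\qquad
  b(u_0,v)=0.
  \]
  By Lemma~\ref{lem:reg} we may assume that $U$ is normal and that these
  vectors are regular. As in Remark~\ref{rem:spec}, we also make regular
  an orthogonal basis of the first summand of~\eqref{eq:defect}, and an
  orthogonal basis that exhibits $\varphi_E$ as a multiple of
  $\pf{\omega}$. The functions
  \[
  g_i=\frac{b(u_i,v)^2}{\varphi(u_i)\varphi(v)}\qquad(1\leq i<r)
  \]
  are then regular on $U$, and $g_i$ is $-a_i\omega$ times a square.
  Proposition~\ref{prop:BU} provides an odd family on a subvariety $U'$
  of codimension $r-1$ where they all vanish.

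  Specialize to the generic point $P$ of $U'$. By Remark~\ref{rem:spec},
  $\varphi_{F(P)}$ is a multiple of $\pf{\omega(P)}$, so the family on
  $U'$ is a splitting family. The vector $\overline v$ is now orthogonal
  to all the $\overline u_i$, so $\varphi_{F(P)}$ has a subform
  \[
  (\pi\otimes\pf{\omega(P)}\otimes\overline\psi)\perp
  \overline\lambda\pi\perp\langle-\omega(P)\overline\lambda\rangle
  \qquad\text{with $\dim\overline\psi=\dim\psi$.}
  \]
  Lemma~\ref{lem:mult}(iii) shows that the defect has dropped.
\end{proof}

The proof gains only one copy of $\pi\otimes\pf{\omega}$. Relative
excellence amplifies this gain to a whole step of the generic splitting
tower.

\begin{thm}
  \label{thm:div}
  Let $F$ be odd-closed, let $\varphi$ have height $h$, and let
  $k\geq1$. If $\varphi$ has a splitting family of dimension at least
  $h(2^{k-1}-1)$, then $\varphi$ is a multiple of a $k$-fold Pfister
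  form.
\end{thm}

\begin{proof}
  Suppose $\varphi$ is a multiple of a $j$-fold Pfister form $\pi$ with
  $0\leq j<k$, and let $r=2^j$. We show that it is a multiple of a
  $(j+1)$-fold Pfister form.

  The defect of any splitting family has the form
  $\dim(\varphi_K)_{\an}$ for some field $K$. Indeed, it is
  $\dim\varphi$ if $\pi\otimes\pf{\omega}$ is isotropic over $F(U)$, and
  otherwise we apply Theorem~\ref{thm:excel} over $F(U)$. So the defect
  takes at most $h$ nonzero values. The given family has dimension at
  least $h(r-1)$, hence at most $h$ applications of
  Lemma~\ref{lem:step} lead to a splitting family of defect zero.

  After a modification of this family, $\varphi_{F(U)}$ is a multiple of
  $\pi\otimes\pf{\omega}$. After a further modification,
  Remark~\ref{rem:spec} shows that $\varphi_{F(P)}$ is a multiple of
  $\pi\otimes\pf{\omega(P)}$ for all $P\in U$. Since $U$ carries a
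  zero-cycle of odd degree and $F$ is odd-closed, we may take for $P$ a
  rational point.
\end{proof}

\section{Forms of dimension $2^n+2^{n-1}$}
\label{sec:main}

In this section $n\geq3$ and $s=2^{n-2}$. We fix an anisotropic form
$\varphi\in I^nF$ on a space $V$ of dimension $6s=2^n+2^{n-1}$, and let
$Q\subset\PP(V)$ be its quadric.

\subsection{Vector bundles over a model of $Q$}
\label{subsec:bundles}

No anisotropic form in $I^n$ has dimension strictly between $0$ and $4s$
or strictly between $4s$ and $6s$ (see~\cite{Kar}). Therefore
\begin{equation}
  \label{eq:gap}
  \dim(\varphi_K)_{\an}\in\{0,4s,6s\}\qquad
  \text{for every field $K\supset F$.}
\end{equation}
As $\varphi$ is not similar to a Pfister form, it is not hyperbolic over
$F(Q)$. Hence $\varphi$ has height $2$, its Witt index over $F(Q)$ is
$s$, and its anisotropic kernel over $F(Q)$ is similar to an $n$-fold
Pfister form.

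Choose totally isotropic subspaces $N_1\subset\dots\subset N_s=N$ of
$V\otimes F(Q)$ with $\dim N_i=i$, where $N_1$ is the line given by the
generic point of $Q$. Let $G=(\ZZ/2)^n$. Choose vectors
$w_g\in N^\perp$, for $g\in G$, whose classes form an orthogonal basis
of $N^\perp/N$ and such that
\begin{equation}
  \label{eq:wg}
  \varphi(w_g)\varphi(w_{g'})\in
  \varphi(w_0)\varphi(w_{g+g'})\,F(Q)^{\times2}
  \qquad\text{for all $g$, $g'\in G$.}
\end{equation}
The subspaces $N_i$ and $N+F(Q)w_g$ define a rational map from $Q$ to a
product of Grassmannians. Let $X$ be the normalization of the closure of
its graph, and let $f\colon X\to Q$ be the projection. Over $X$ we have
totally isotropic subbundles
\[
f^*\OO(-1)=\N_1\subset\dots\subset\N_s=\N\subset V\otimes\OO_X
\]
and pairwise orthogonal line subbundles $\M_g$ of the quadratic bundle
$\K=\N^\perp/\N$.

Let $B\subset X$ be the closed set of points at which the quadratic form
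vanishes on some $\M_g$. For $z\in B$ the Witt index of $\varphi_{F(z)}$
exceeds $s$, so by~\eqref{eq:gap}
\begin{equation}
  \label{eq:B}
  \varphi_{F(z)}\text{ is hyperbolic for every $z\in B$.}
\end{equation}
On the complement of $B$ we have
\begin{equation}
  \label{eq:K}
  \K=\bigoplus_{g\in G}\M_g\qquad\text{and}\qquad
  \M_g\otimes\M_{g'}\simeq\M_0\otimes\M_{g+g'}.
\end{equation}
The second formula follows from~\eqref{eq:wg}, because on a normal
variety a generic isometry between nonsingular quadratic line bundles is
an isomorphism.

\begin{lemma}
  \label{lem:segre}
  For $0<j<s$, the class
  $\xi_j=f_*\bigl(c_j(-\N)\cap[X]\bigr)\in\Ch^j(Q)$ vanishes over an
  algebraic closure of $F$.
\end{lemma}

\begin{proof}
  Let $H$ be the hyperplane class of $Q$. Over an algebraic closure we
  have $\xi_j=\epsilon H^j$ for some $\epsilon\in\ZZ/2$. The bundle
  $\PP(\N)$ of lines in $\N$ maps to $Q$ in two ways: through $X$, and
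  by viewing a line in $\N$ as a line in $V$. Let
  $\Gamma\in\Ch(Q\times Q)$ be the resulting image of $[\PP(\N)]$. By
  the definition of Segre classes,
  $\xi_j=\pr_{1*}(\Gamma\cdot\pr_2^*H^{s-1+j})$.

  Over $K=F(Q)$, the quadric contains a projective subspace of dimension
  $j$; let $l$ be its class. The class
  $\zeta=\pr_{2*}(\Gamma\cdot\pr_1^*l)$ on $Q_K$ has dimension $s-1+j$,
  and
  \[
  \deg(H^{s-1+j}\cdot\zeta)=\deg(\xi_j\cdot l)=\epsilon.
  \]
  A quadric of Witt index $s$ carries no cycle of odd degree in any
  dimension $m$ with $s\leq m<\frac12\dim Q$ (see \cite[\S72]{EKM}).
  Therefore $\epsilon=0$.
\end{proof}

\subsection{A splitting family}

\begin{prop}
  \label{prop:family}
  The form $\varphi$ has a splitting family of dimension $s-2$.
\end{prop}

We use the constructions of the appendix. Let
$\widetilde U\subset X\times X$ be the open set of pairs $(z,z')$ such
that the lines $f(z)$ and $f(z')$ are not orthogonal, and let
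$p\colon\widetilde U\to U$ be the quotient by the switch. The variety
$U$ is projective and birational over the variety $U_Q$ of nondegenerate
planes in $V$ (see \S\ref{app:quad}). Hence it is almost complete, of
dimension $12s-4$. The cover $p$ determines a line bundle $\LL$ and a
section $\omega$ of $\LL^{\otimes2}$ as in \S\ref{app:cover}. Since
$\widetilde U$ maps to $Q$, it is even, so the degree is defined on
$A_0(U)$, where
\[
A_*(U)=\coker\bigl(p_*\colon\Ch_*(\widetilde U)\to\Ch_*(U)\bigr).
\]
For a bundle $\mathcal E$ on $X$, put
$\mathcal E^\flat=p_*\pr_1^*\mathcal E$. The bundle $\T=\N_1^\flat$ is
the pull-back of the tautological plane bundle. We set
\[
t=c_1(\LL),\qquad y=c_2(\T),\qquad\sigma_i=c_i(-\N^\flat),
\]
viewed as operators on $A_*(U)$. By Lemma~\ref{lem:theta},
$c(\T)=1+t+y$. The family will be a component of a cycle representing
\[
\kappa=(t^{4s}+y^{2s})\,y^{3s-1}\sigma_s\cap[U]\in A_{s-2}(U).
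\]

The trace of $p$ gives a map $\N^\flat\to V\otimes\OO_U$, whose
pull-back at $(z,z')$ is the sum map $\N_z\oplus\N_{z'}\to V$. Let
$C\subset U$ be the closed set where it is not injective. For $P\in C$,
the intersection $\N_z\cap\N_{z'}$ descends to a nonzero totally
isotropic subspace of $V\otimes F(P)$. Thus $C$ is even. Let
$B'=p(\pr_1^{-1}B)$, which is also closed in $U$.

\begin{lemma}
  \label{lem:support}
  The class $\kappa$ is represented by a cycle supported on $B'\cup C$.
\end{lemma}

\begin{proof}
  Let $U'=U\setminus(B'\cup C)$. It suffices to prove that
  $(t^{4s}+y^{2s})\sigma_s$ acts as zero on $A_*(U')$. All the formulas
  in this proof are identities between operators on that group.

  By~\eqref{eq:K} and Lemma~\ref{lem:theta}, we have
  $c(\M_g^\flat)=1+t+\theta_0+\eta_g$, where $\theta_0$ and $\eta_g$
  have degree $2$ and $g\mapsto\eta_g$ is additive. The polynomial
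  $\prod_g(T+\eta_g)$ is therefore additive in $T$:
  \[
  \prod_{g\in G}(T+\eta_g)=T^{2^n}+\sum_{i<n}D_iT^{2^i},
  \]
  where $D_i$ has degree $2(2^n-2^i)\geq2^n=4s$. Substituting
  $T=1+t+\theta_0$, we find
  \begin{equation}
    \label{eq:dickson}
    c_i(\K^\flat)=0\qquad\text{for $0<i<4s$.}
  \end{equation}

  The bundle $V\otimes\OO_X$ has a filtration with quotients $\N$, $\K$
  and $\N^\vee$. Since $\N$ is filtered by line bundles,
  Lemma~\ref{lem:theta} gives $c((\N^\vee)^\flat)=c(\N^\flat)$. Hence
  \[
  c(\N^\flat)^2\,c(\K^\flat)=(1+t)^{6s}=(1+t^{2s})^3.
  \]
  In view of~\eqref{eq:dickson}, $c(\N^\flat)^2$ agrees in degrees below
  $4s$ with $c(\T)^{2s}=1+t^{2s}+y^{2s}$. As $\N^\flat$ has rank $2s$,
  the difference $\delta=c(\N^\flat)^2-c(\T)^{2s}$ is homogeneous of
  degree $4s$. Dividing by $c(\T)^2$ yields
  \[
  c(\N^\flat/\T)^2-c(\T)^{2s-2}=\delta\,c(\T)^{-2}.
  \]
  The left side has no term of degree above $4s-4$, so $\delta=0$.
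  Multiplying the equation $c(\N^\flat)^2=c(\T)^{2s}$ by $c(-\N^\flat)$,
  we obtain
  \[
  c(\N^\flat)=(1+t^{2s}+y^{2s})\sum_i\sigma_i.
  \]
  The components of degrees $3s$ and $5s$ read
  \[
  0=\sigma_{3s}+t^{2s}\sigma_s\qquad\text{and}\qquad
  0=\sigma_{5s}+t^{2s}\sigma_{3s}+y^{2s}\sigma_s.
  \]
  Away from $C$, the bundle $\N^\flat$ is a subbundle of $V\otimes\OO$
  with quotient of rank $4s$, so $\sigma_{5s}=0$. Eliminating
  $\sigma_{3s}$ gives $(t^{4s}+y^{2s})\sigma_s=0$.
\end{proof}

\begin{lemma}
  \label{lem:degree}
  We have $\deg(t^{s-2}\cap\kappa)=1$.
\end{lemma}

\begin{proof}
  The bundle $\T$ is a subbundle of a trivial bundle of rank $6s$, so
  its Chern roots satisfy $x_1^{6s}=x_2^{6s}=0$. Hence
  \[
  t^{4s}y^{3s-1}=(x_1^{4s}+x_2^{4s})(x_1x_2)^{3s-1}=0,
  \]
  and we have to compute the degree of
  $t^{s-2}y^{5s-1}\sigma_s\cap[U]$.

  Let $\theta_i=c_2((\N_i/\N_{i-1})^\flat)$ for $1\leq i\leq s$, with
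  $\N_0=0$, and let $h_j$ be the complete symmetric polynomial of degree
  $j$. Then
  \[
  c(-\N^\flat)=\prod_{i=1}^s(1+t+\theta_i)^{-1}
  =\sum_{j\geq0}(1+t)^{-s-j}\,h_j(\theta_1,\dots,\theta_s).
  \]
  Since $(1+t)^{-s}=1+t^s+\cdots$, there are constants
  $\epsilon_j\in\ZZ/2$ such that
  \[
  \sigma_s=t^s+\sum_{j=1}^{s/2}\epsilon_j\,t^{s-2j}\,
  h_j(\theta_1,\dots,\theta_s).
  \]
  By Proposition~\ref{prop:square}, the class
  $h_j(\theta_1,\dots,\theta_s)\cap[U]$ equals
  $\sq(c_j(-\N)\cap[X])$, and its push-forward to $U_Q$ is $\sq(\xi_j)$.
  So the $j$-th term of the sum contributes
  \[
  \epsilon_j\deg\bigl(t^{2(s-1-j)}y^{5s-1}\cap\sq(\xi_j)\bigr).
  \]
  This is zero by Lemma~\ref{lem:segre} and
  Proposition~\ref{prop:vanish}, applied with $k=s+1$.

  What remains is the degree of $c_1^{2s-2}c_2^{5s-1}$ for the
  tautological bundle on $\Gr_2(V)$. As $c_2^{5s-1}$ is the class of the
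  Grassmannian of planes in a subspace of dimension $s+1$, this number
  is the Pl\"ucker degree of that Grassmannian, namely the Catalan
  number $\frac1s\binom{2s-2}{s-1}$. It is odd because $s$ is a power
  of~$2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
  By the two lemmas, $B'\cup C$ contains a closed subvariety $Z$ of
  dimension $s-2$ with $\deg(t^{s-2}\cap[Z])=1$. Thus $\LL$ and $\omega$
  restrict to an odd family on $Z$. Since $C$ is even, $Z$ lies in $B'$.
  Some point of $\widetilde U$ above the generic point of $Z$ is
  therefore mapped into $B$ by $\pr_1$. Its residue field is
  $F(Z)(\sqrt\omega)$, and $\varphi$ is hyperbolic over this field
  by~\eqref{eq:B}.
\end{proof}

\subsection{The structure theorem}

\begin{thm}
  \label{thm:main}
  Let $F$ be a field of characteristic different from $2$, let $n\geq3$,
  and let $\varphi\in I^nF$ be an anisotropic form of dimension
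  $2^n+2^{n-1}$. There exist a finite extension $L/F$ of odd degree, an
  $(n-2)$-fold Pfister form $\pi$ over $L$, and an Albert form $\alpha$
  over $L$ such that
  \[
  \varphi_L\simeq\pi\otimes\alpha.
  \]
\end{thm}

\begin{proof}
  We may assume that $F$ is odd-closed. The form $\varphi$ has height
  $2$, and by Proposition~\ref{prop:family} it has a splitting family of
  dimension
  \[
  s-2=2(2^{n-3}-1).
  \]
  Theorem~\ref{thm:div} with $k=n-2$ gives
  $\varphi\simeq\pi\otimes\psi$, where $\pi$ is an $(n-2)$-fold Pfister
  form and $\dim\psi=6$. Let $d$ be the signed discriminant of $\psi$,
  so that $\psi\equiv\pf{d}\bmod I^2F$. Then $\pi\otimes\pf{d}$ lies in
  $I^nF$ and has dimension $2^{n-1}$. It is hyperbolic by the Hauptsatz,
  so $d\pi\simeq\pi$. Multiplying one diagonal entry of $\psi$ by $d$,
  we get an Albert form $\alpha$ with $\varphi\simeq\pi\otimes\alpha$.
\end{proof}

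Properties that are insensitive to extensions of odd degree now follow
over $F$ itself. For example:

\begin{cor}
  With $\varphi$ as in Theorem~\ref{thm:main}, the Witt index of
  $\varphi\otimes\chi$ is divisible by $2^{n-2}$ for every form $\chi$
  over $F$.
\end{cor}

\begin{proof}
  The Witt index may be computed over $L$. The Witt index of a multiple
  of an anisotropic Pfister form $\pi$ is divisible by $\dim\pi$;
  see~\cite{WS}.
\end{proof}

\section*{Appendix: Cycles on symmetric squares}
\renewcommand{\thesection}{\Alph{section}}
\setcounter{section}{1}
\setcounter{subsection}{0}
\setcounter{lemma}{0}

All schemes in this appendix are quasi-projective over $F$.

\subsection{Double covers}
\label{app:cover}

Let $p\colon\widetilde U\to U$ be an \'etale double cover with
involution $\iota$. Write $p_*\OO=\OO\oplus\LL$, where $\LL$ is the line
bundle of anti-invariant functions. Multiplication identifies
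$\LL^{\otimes2}$ with $\OO$; let $\omega$ be the section that
corresponds to $1$. The points above $P\in U$ have residue field
$F(P)\bigl(\sqrt{\omega(P)}\bigr)$. We put $t=c_1(\LL)$ and
\[
A_*(U)=\coker\bigl(p_*\colon\Ch_*(\widetilde U)\to\Ch_*(U)\bigr).
\]
Chern classes of bundles on $U$ act on $A_*(U)$, by the projection
formula. If we equip each scheme over $U$ with the induced cover, the
groups $A_*$ inherit flat pull-backs and proper push-forwards. For an
open subset $U'\subset U$, the restriction $A_*(U)\to A_*(U')$ is
surjective and its kernel is generated by the cycles on $U\setminus U'$.
This follows from the same statement for $\Ch_*$, because cycles on
$p^{-1}(U')$ extend to $\widetilde U$.

\begin{lemma}
  \label{lem:theta}
  For line bundles $\M$, $\M'$ on $\widetilde U$, the following
  equalities of operators hold on $A_*(U)$:
  \[
  c_1(p_*\M)=t,\qquad
  c_2\bigl(p_*(\M\otimes\M')\bigr)=c_2(p_*\M)+c_2(p_*\M').
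  \]
\end{lemma}

\begin{proof}
  If $\M=p^*\mathcal A$ and $a=c_1(\mathcal A)$, then
  $p_*\M=\mathcal A\oplus(\mathcal A\otimes\LL)$ has total Chern class
  $1+t+(a^2+at)$. Since $a^2+at$ is additive in $a$, the lemma holds for
  bundles pulled back from $U$. We reduce to this case.

  Let $Y\to U$ be the bundle of lines in $p_*\M$, with tautological line
  bundle $\mathcal A$. The pull-back $A_*(U)\to A_{*+1}(Y)$ is
  injective: capping with $c_1(\mathcal A)$ and pushing forward is a
  left inverse. On the double cover of $Y$, we have
  $p^*\mathcal A\subset\M\oplus\iota^*\M$. The projection
  $p^*\mathcal A\to\M$ vanishes on a closed set $D$ that is disjoint
  from $\iota(D)$. Every cycle on $p(D)$ is therefore in the image of
  $p_*$, and $A_*(Y)=A_*(Y\setminus p(D))$. Over $Y\setminus p(D)$ we
  have $\M\simeq p^*\mathcal A$. It remains to repeat the construction
  with $\M'$.
\end{proof}

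\subsection{Squares of cycles}

Let $X$ be a scheme and let $\widetilde U\subset X\times X$ be an open
subset that is stable under the switch $\iota$ and does not meet the
diagonal. The quotient map $p\colon\widetilde U\to U$ is an \'etale
double cover. For a bundle $\mathcal E$ on $X$, we put
$\mathcal E^\flat=p_*\pr_1^*\mathcal E$. If $\xi$ is an $i$-dimensional
cycle on $X$, the restriction of $\xi\times\xi$ to $\widetilde U$ is
invariant under $\iota$. It is therefore the pull-back of a unique cycle
$\sq(\xi)$ on $U$. For a variety $X$ we have $\sq([X])=[U]$.

\begin{prop}
  \label{prop:square}
  The map $\sq$ induces a homomorphism $\Ch_i(X)\to A_{2i}(U)$, and
  \begin{equation}
    \label{eq:square}
    \sq\bigl(c_1(\M)\cap\xi\bigr)=c_2(\M^\flat)\cap\sq(\xi)
  \end{equation}
  for every line bundle $\M$ on $X$. It commutes with field extensions.
  It also commutes with push-forward along a proper morphism
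  $f\colon X'\to X$, when $X'$ is equipped with the open set
  $(f\times f)^{-1}(\widetilde U)$.
\end{prop}

\begin{proof}
  The last two assertions hold at the level of cycles, as one checks
  after applying the injective map $p^*$. In the same way,
  \[
  \sq(\xi+\xi')=\sq(\xi)+\sq(\xi')+p_*(\xi\times\xi'),
  \]
  so $\sq$ is additive as a map from cycles to $A_*(U)$.

  Let $Z\subset X$ be a closed subvariety and let $u$ be a nonzero
  section of $\M|_Z$, with zero scheme $D$. Then $\pr_1^*u$ defines a
  section of $\M^\flat$ over the quotient of
  $(Z\times Z)\cap\widetilde U$. Its pull-back under $p$ is
  $(\pr_1^*u,\pr_2^*u)$, which is locally a regular sequence with zero
  scheme $D\times D$. By \cite[Example~3.2.16]{Ful},
  \[
  \sq([D])=c_2(\M^\flat)\cap\sq([Z]).
  \]
  Every nonzero rational function on $Z$ is a quotient of two such
  sections for a suitable $\M$, so $\sq$ respects rational equivalence.
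  The last equation also proves \eqref{eq:square} for globally generated
  line bundles. These generate the Picard group, so the general case
  follows from Lemma~\ref{lem:theta}.
\end{proof}

\subsection{Quadrics}
\label{app:quad}

Let $\varphi$ be an anisotropic form on a space $V$ of dimension
$m\geq3$, with quadric $Q$. Let $\widetilde U_Q\subset Q\times Q$ be the
set of pairs of isotropic lines that are not orthogonal. Taking the span
of the two lines identifies the quotient $U_Q$ with the open set of
nondegenerate planes in $\Gr_2(V)$. A degenerate plane contains an
isotropic vector over its field of definition, so $U_Q$ is almost
complete. Since $\widetilde U_Q$ is even, the degree is defined on
$A_0(U_Q)$. It is unchanged by any field extension over which $\varphi$
stays anisotropic. The trace identifies $\OO(-1)^\flat$ with the
tautological plane bundle, and we let $y$ be the second Chern class of
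this bundle.

\begin{prop}
  \label{prop:vanish}
  Let $3\leq k\leq m/2$ and $0\leq j\leq k-2$. If $\xi\in\Ch^j(Q)$
  vanishes over an algebraic closure $\overline F$ of $F$, then
  \[
  \deg\bigl(t^{2(k-2-j)}y^{m-k}\cap\sq(\xi)\bigr)=0.
  \]
\end{prop}

\begin{proof}
  Let $F_1\subset F_2$ be the function fields of $\Gr_k(V)$ over $F$ and
  over $\overline F$. Let $i\colon Z\to Q_{F_1}$ be the section of $Q$
  by the generic $k$-dimensional subspace. The extension $F_1/F$ is
  purely transcendental, so we may compute the degree over $F_1$. There
  $i_*i^*\xi$ is the product of $\xi$ and the $(m-k)$-th power of the
  hyperplane class. By Proposition~\ref{prop:square}, the number in the
  statement is the degree of
  \begin{equation}
    \label{eq:onZ}
    t^{2(k-2-j)}\cap\sq(i^*\xi)\in A_0(U_Z).
  \end{equation}

  We claim that $Z$ is anisotropic over $F_2$. Otherwise, the universal
  family of sections of $Q$ over $\Gr_k(V)_{\overline F}$ would have a
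  rational section. The family is proper and its base is smooth, so
  every fiber would have a rational point. Then all the $k$-dimensional
  subforms of $\varphi_K$ would be isotropic, for every field
  $K\supset\overline F$. But $\varphi_K$ has Witt index at least $k$, so
  for $K=\overline F(t_1,\dots,t_k)$ it contains the anisotropic form
  $\langle t_1,\dots,t_k\rangle$. This proves the claim.

  The degree of~\eqref{eq:onZ} may thus be computed over $F_2$, where
  $i^*\xi=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ara}
J.~K. Arason, \emph{Excellence of $F(\varphi)/F$ for $2$-fold Pfister
forms}, Appendix~II to R.~Elman, T.~Y. Lam and A.~R. Wadsworth,
\emph{Amenable fields and Pfister extensions}, Queen's Papers in Pure
and Appl. Math. \textbf{46} (1977).

\bibitem{AP}
J.~K. Arason and A.~Pfister, \emph{Quadratische Formen \"uber affinen
Algebren und ein algebraischer Beweis des Satzes von Borsuk--Ulam},
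J. Reine Angew. Math. \textbf{331} (1982), 181--184.

\bibitem{Bro}
P.~Brosnan, \emph{Steenrod operations in Chow theory}, Trans. Amer.
Math. Soc. \textbf{355} (2003), 1869--1903.

\bibitem{EKM}
R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and
geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ.,
vol.~56, 2008.

\bibitem{Ful}
W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{Hof}
D.~W. Hoffmann, \emph{On the dimensions of anisotropic quadratic forms
in $I^4$}, Invent. Math. \textbf{131} (1998), 185--198.

\bibitem{Izh}
O.~T. Izhboldin, \emph{On the nonexcellence of field extensions
$F(\pi)/F$}, Doc. Math. \textbf{1} (1996), 127--136.

\bibitem{Kahn}
B.~Kahn, \emph{Formes quadratiques de hauteur et de degr\'e $2$}, Indag.
Math. (N.S.) \textbf{7} (1996), 47--66.

\bibitem{Kar}
N.~A. Karpenko, \emph{Holes in $I^n$}, Ann. Sci. \'Ecole Norm. Sup. (4)
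\textbf{37} (2004), 973--1002.

\bibitem{Kn}
M.~Knebusch, \emph{Generic splitting of quadratic forms, II}, Proc.
London Math. Soc. (3) \textbf{34} (1977), 1--31.

\bibitem{Lam}
T.~Y. Lam, \emph{Introduction to quadratic forms over fields}, Grad.
Stud. Math., vol.~67, Amer. Math. Soc., 2005.

\bibitem{Mer}
A.~S. Merkurjev, \emph{Rost's degree formula}, notes of a mini-course,
Lens, 2001.

\bibitem{MT}
A.~S. Merkurjev and J.-P. Tignol, \emph{Excellence of function fields of
conics}, arXiv:1512.00236.

\bibitem{Pf}
A.~Pfister, \emph{Quadratische Formen in beliebigen K\"orpern}, Invent.
Math. \textbf{1} (1966), 116--132.

\bibitem{Vis}
A.~Vishik, \emph{Motives of quadrics with applications to the theory of
quadratic forms}, Geometric methods in the algebraic theory of quadratic
forms, Lecture Notes in Math., vol.~1835, Springer, 2004, 25--101.

\bibitem{WS}
A.~R. Wadsworth and D.~B. Shapiro, \emph{On multiples of round and
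Pfister forms}, Math. Z. \textbf{157} (1977), 53--62.

\end{thebibliography}

\end{document}
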